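\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Minimal Poisson matchings via transport with a source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study matchings between two independent Poisson processes in $\R^d$, $d\ge2$, that no finite rearrangement can improve, the cost of an edge being given by the $\gamma$-th power of its length. We approximate them by finite transport problems in which the supply is an unknown, and we compare the dual variables of these problems. This gives three results. For every real $\gamma$, almost surely no such matching leaves a point unmatched, which answers a question of Holroyd, Janson and W\"astlund. In the plane no translation-invariant matching locally minimizes total length, which answers a question of Holroyd. For $\gamma<0$ there is almost surely exactly one minimal matching, and it is a finitary factor of the points.
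\end{abstract}

\maketitle

\section{Introduction}

This paper concerns optimal transport between two independent Poisson processes $\cR$ and $\cB$ of unit intensity in $\R^d$, whose points we call red and blue. A \emph{matching} is a set $M\subset\cR\times\cB$ of disjoint pairs, called edges. It is \emph{perfect} if it covers every point. Given $\gamma\in\R$, the cost of an edge is
\[
c(x,y):=|x-y|^\gamma\ \text{ if }\gamma>0,\qquad \log|x-y|\ \text{ if }\gamma=0,\qquad -|x-y|^\gamma\ \text{ if }\gamma<0 .
\]
The total cost of a perfect matching is not finite, so optimality has to be local. Call a set $F\subset\cR\cup\cB$ \emph{$M$-closed} if it contains the partner of each of its matched points. Following \cite{HJW}, we say that $M$ is \emph{$\gamma$-minimal} if, for every finite $M$-closed set $F$,
\[
\begin{array}{c}
M|_F\text{ has the largest number of edges among matchings of }F,\\
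\text{and the least cost among those with that number of edges.}
\end{array}\leqno(M)
\]
A random matching is \emph{invariant} if the law of $(\cR,\cB,M)$ is invariant under translations; extra randomness is allowed. It is a \emph{factor} if it is a measurable function of $(\cR,\cB)$ that commutes with translations.

\medskip

On the line these matchings are well understood. Holroyd, Janson and W\"astlund \cite{HJW} proved that for $d=1$ every minimal matching is perfect, and that for $\gamma<1$ there is exactly one, which is a finitary factor. For $d\ge2$ they constructed invariant minimal matchings when $d\ge3$ or $\gamma<1$, and they left open whether a minimal matching can have unmatched points. An invariant one cannot, by mass transport. The difficulty is that $(M)$ involves no invariance, so one has to exclude, for instance, a single unmatched red point in the whole space. Their uniqueness and factor theorems for real $\gamma$ are also one-dimensional.

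The planar case with $\gamma=1$ has a longer history. Holroyd \cite{Hol} showed that invariant matchings which locally minimize length exist for $d=1$ and $d\ge3$, and asked about $d=2$. Such a matching would have no crossing edges, so it was a natural candidate for the crossing problem of \cite{HPPS}. Huesmann, Mattesini and Otto ruled out invariant minimal matchings in the plane for $\gamma=2$ \cite{HMO1}, and then for all $\gamma>1$ \cite{HMO2}. They approximate the displacement by the solution of an elliptic equation \cite{Koch}. This needs a strictly convex cost and does not reach $\gamma=1$. There has since been much progress on the cost and the displacement in large finite boxes \cite{AGGT,GKT,HW}. To our knowledge the questions above have remained open.

\medskip

Our approach comes from the work of Jacobs, Kim and Tong \cite{JKT} on Darcy's law with growth. They handle a change of mass by keeping the usual transport cost and making the source one of the unknowns. They then pass to the dual problem, where the pressure obeys a comparison principle and can be confined by barriers. A finite window of a Poisson configuration also has unequal masses, and we treat it in the same way. The dual variables then depend monotonically on the window. Their limits commute with translations, yet they control every minimal matching, invariant or not.

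\subsection{The finite problem with a source}

Let $A\subset\cB$ be finite. We serve the points of $A$ from a set of red points which is itself to be chosen:
\begin{equation}\label{eq:primal0}
\min_{S\subset\cR,\ |S|=|A|}\ \ \min_{\sigma:A\to S\text{ bijective}}\ \sum_{y\in A}c(\sigma(y),y).
\end{equation}
The dual problem is
\begin{equation}\label{eq:dual0}
\max\Big\{\sum_{y\in A}v(y)-\sum_{x\in\cR}p(x)\ :\ p\ge0,\quad v(y)\le c(x,y)+p(x)\Big\}.
\end{equation}
The variable $p$ plays the part of the pressure. It is nonnegative, and it vanishes where the supply is not used. One may also read $p(x)$ as the price of $x$, and $v(y)$ as the amount paid by $y$. The comparison principle says that the least solution of \eqref{eq:dual0} goes up when blue points are added and down when red points are added.

\subsection{Assumptions and main results}

Throughout the paper $d\ge2$ and $\gamma\in\R$. The first theorem makes no invariance or measurability assumption on the matching.

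\begin{theorem}\label{main:1}
Almost surely, every $\gamma$-minimal matching of $\cR$ and $\cB$ is perfect.
\end{theorem}

The second answers the question of \cite{Hol}.

\begin{theorem}\label{main:2}
For $d=2$ there is no invariant $1$-minimal matching.
\end{theorem}

Combined with \cite{HJW,HMO2}, this completes the classification: for $d\ge2$ and real $\gamma$, an invariant $\gamma$-minimal matching exists if and only if $d\ge3$ or $\gamma<1$.

When $\gamma<0$ the dual variables have finite limits, and the full one-dimensional picture carries over.

\begin{theorem}\label{main:3}
Let $\gamma<0$. Almost surely the following hold.
\begin{itemize}
\item[(a)] {\rm(Uniqueness)} There is exactly one $\gamma$-minimal matching $M^*$. It is a factor.
\item[(b)] {\rm(Finite dependence)} For each $x\in\cR$ there is $r<\infty$ with this property. In any locally finite configuration that agrees with $(\cR,\cB)$ within distance $r$ of $x$, every $\gamma$-minimal matching gives $x$ the partner $M^*(x)$.
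\end{itemize}
\end{theorem}

We do not decide uniqueness for $\gamma\ge0$, the existence of non-invariant minimal matchings for $d=2$ and $\gamma\ge1$, or the crossing problem itself.

Several ingredients are borrowed. The finite-dimensional statements of Sections \ref{sec:dual} and \ref{sec:comp} are classical in the theory of assignment markets \cite{Sh,SS,Leo,DGS}. We prove them with the level set argument of \cite{JKT,JKT2}; see \cite{LS} for a general theory. As in \cite{HMO1}, the contradiction in Theorem \ref{main:2} comes from setting the ergodic theorem against the lower bound of \cite{AKT}. Here a pair of barriers for the dual variable takes the place of harmonic approximation. Trapping a matching between two extreme boundary conditions is familiar from the mean field model \cite{Was}. For the lattice monomer-dimer model, uniqueness of the ground state was proved in \cite{KR} by perturbing independent weights, which are not available in our setting.

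\subsection{Organization of the paper}
Section \ref{sec:prelim} lists the facts about Poisson processes that we need. Section \ref{sec:dual} sets up the finite problem, and Section \ref{sec:comp} proves the comparison principle. Theorem \ref{main:1} follows in Section \ref{sec:perfect}. Section \ref{sec:plane} constructs the barriers and proves Theorem \ref{main:2}. In Section \ref{sec:limit} we obtain two extreme matchings for $\gamma<0$ as limits of finite problems. Section \ref{sec:coincide} shows that they coincide and deduces Theorem \ref{main:3}.

\section{Preliminary Results}\label{sec:prelim}

We write $Q_L:=[0,L)^d$, and $D_L$ for the closed ball of radius $L$ about the origin. The pair $(\cR,\cB)$ is ergodic under translations. We use two more standard facts; see \cite{LP}.

\begin{lemma}\label{lem:poisson}
\begin{itemize}
\item[(a)] {\rm(Mecke)} Let $\mathcal P(z,\cR,\cB)$ be a measurable property. Then $\mathcal P(z,\cR,\cB)$ holds almost surely for almost every $z\in\R^d$ if and only if, almost surely, $\mathcal P(x,\cR\setminus\{x\},\cB)$ holds for all $x\in\cR$.
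\item[(b)] {\rm(Mass transport)} Let $F(x,y)\ge0$ be a measurable function of $(x,y,\cR,\cB)$ that is unchanged when all four are translated together. Then
\[
\E\sum_{x\in\cR\cap Q_1}\sum_{y\in\cB}F(x,y)=\E\sum_{y\in\cB\cap Q_1}\sum_{x\in\cR}F(x,y).
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:ties}
For $y\ne y'$, the level sets of $c(\cdot,y)$ and of $c(\cdot,y)-c(\cdot,y')$ are Lebesgue null. Almost surely, distinct finite matchings have distinct costs.
\end{lemma}

\begin{proof}
Both functions are real analytic and nonconstant on the connected set $\R^d\setminus\{y,y'\}$, which gives the first claim. If two finite matchings differ, they treat some red point $x$ differently. Equality of their costs then places $x$ in one of countably many such level sets, all determined by $(\cR\setminus\{x\},\cB)$. Lemma \ref{lem:poisson}(a) excludes this.
\end{proof}

\begin{theorem}[\cite{AKT}]\label{thm:AKT}
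Take $n$ red and $n$ blue points, independent and uniform in the unit square. For large $n$, the least total length of a perfect matching has expectation at least a constant times $\sqrt{n\log n}$.
\end{theorem}

\section{Properties of the Primal and Dual Problems}\label{sec:dual}

\subsection{Duality}
Let $G$ and $A$ be finite sets with $|G|\ge|A|$, and let $c:G\times A\to\R$ be any function. The primal problem $(G,A)$ is to minimize $\sum_yc(\sigma(y),y)$ over injections $\sigma:A\to G$.

\begin{definition}
A pair of functions $p:G\to[0,\infty)$ and $v:A\to\R$ is \emph{feasible} if $v(y)\le c(x,y)+p(x)$ for all $x,y$. An edge $(x,y)$ is \emph{tight} if equality holds, and an injection is tight if all its edges are. A feasible pair is a \emph{supersolution} if it has a tight injection $\sigma$. It is a \emph{solution} if $\sigma$ can be chosen so that, in addition, $p=0$ outside $\sigma(A)$.
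\end{definition}

\begin{prop}\label{prop:duality}
Solutions exist, and the injection of a solution is optimal. If $(p,v)$ is any solution and $\sigma$ is any optimal injection, then $\sigma$ is tight and $p=0$ outside $\sigma(A)$.
\end{prop}

\begin{proof}
For an injection $\sigma$ and a feasible pair $(p,v)$,
\[
\sum_{y}c(\sigma(y),y)-\Big(\sum_Av-\sum_Gp\Big)=\sum_y\big(c(\sigma(y),y)+p(\sigma(y))-v(y)\big)+\sum_{x\notin\sigma(A)}p(x).
\]
Every term on the right is nonnegative. By linear programming duality and the integrality of the assignment polytope, the left side vanishes for some choice of $\sigma$ and $(p,v)$. All the claims follow.
\end{proof}

\subsection{A source of zero cost}\label{sec:free}
For $\gamma<0$ we also need finite sets $G\subset\cR$ and $A\subset\cB$ of arbitrary sizes. The \emph{free problem} $(G,A)$ is to minimize the cost over all matchings of $G\cup A$, with no charge for unmatched points. It is the primal problem obtained by adjoining to $G$ more than $|A|$ extra elements, each at cost $0$ from every point of $A$.

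In any solution one extra element is unused, so $v\le0$. If an extra element $s$ serves $y$, then $0\le p(s)=v(y)\le0$. Thus the solutions do not depend on the number of extra elements. They are the feasible pairs with $v\le0$ that have a tight matching for which
\begin{equation}\label{eq:free}
p=0\text{ at unmatched red points},\qquad v=0\text{ at unmatched blue points}.
\end{equation}
Consequently every solution satisfies
\begin{equation}\label{eq:bounds}
-\dist(y,\cR)^\gamma\le v(y)\le0,\qquad p(x)=\max\Big\{0,\ \max_{y\in A}\big(v(y)+|x-y|^\gamma\big)\Big\}.
\end{equation}
Since $c<0$, an optimal matching for the free problem never leaves points of both colors unmatched, so it has the largest possible number of edges. Hence, for $\gamma<0$, condition $(M)$ says exactly that $M|_F$ is optimal for the free problem on $F$.

\section{Comparison Principles}\label{sec:comp}

\begin{prop}\label{prop:comp}
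The problem $(G,A)$ has a solution $(p_{G,A},v_{G,A})$ which lies below every supersolution.
\end{prop}

\begin{proof}
Let $(p,v)$ be a solution with injection $\sigma$, and let $(q,u)$ be a supersolution with injection $\tau$. We claim that $(\min(p,q),\min(v,u))$ is a solution. It is clearly feasible. Put
\[
U:=\{x\in G:q(x)<p(x)\},\qquad V:=\{y\in A:u(y)<v(y)\}.
\]
If $\sigma(y)\in U$, then
\[
u(y)\le c(\sigma(y),y)+q(\sigma(y))<c(\sigma(y),y)+p(\sigma(y))=v(y).
\]
If $y\in V$, then
\[
c(\tau(y),y)+q(\tau(y))=u(y)<v(y)\le c(\tau(y),y)+p(\tau(y)).
\]
Therefore
\[
\sigma^{-1}(U)\subset V\subset\tau^{-1}(U).
\]
Since $p>0$ on $U$, we have $U\subset\sigma(A)$. So the first set has $|U|$ elements, while the last has at most $|U|$. The three sets are thus equal, and both $\sigma$ and $\tau$ map $V$ onto $U$. The injection that equals $\tau$ on $V$ and $\sigma$ elsewhere has range $\sigma(A)$, and it is tight for the pair of minima. This proves the claim.

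The set of solutions is closed and bounded below, so it contains a minimizer of $\sum p+\sum v$. By the claim, this minimizer lies below every supersolution.
\end{proof}

We call $(p_{G,A},v_{G,A})$ the \emph{least solution}.

\begin{corollary}\label{cor:mono}
If $G\subset G'$ and $A'\subset A$, then $v_{G',A'}\le v_{G,A}$ on $A'$.
\end{corollary}

\begin{proof}
Restrict $v_{G,A}$ to $A'$, and extend $p_{G,A}$ to $G'$ by large values. The result is a supersolution for $(G',A')$.
\end{proof}

The least solution also determines what happens when one red point is inserted.

\begin{lemma}\label{lem:insert}
Let $(p,v)$ be the least solution for $(G,A)$. Let $x\notin G$, and put
\[
a:=\max\Big\{0,\ \max_{y\in A}\big(v(y)-c(x,y)\big)\Big\}.
\]
Extended by $p(x):=a$, the pair $(p,v)$ is a solution for $(G\cup\{x\},A)$. In particular, an optimal injection for that problem uses $x$ if $a>0$, and it can send $y$ to $x$ only if $v(y)-c(x,y)=a$.
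\end{lemma}

\begin{proof}
The extended pair is feasible. Let $\sigma$ be the injection of $(p,v)$. If $a=0$, then $\sigma$ still works. Otherwise choose $y^*$ with $v(y^*)-c(x,y^*)=a$. Allow a step from $x'\in G$ to $\sigma(y)$ whenever $(x',y)$ is tight, and let $S\subset\sigma(A)$ be the set reachable from $x_1:=\sigma(y^*)$, including $x_1$.

Suppose that $p>0$ on $S$. No tight edge joins $S$ to $A\setminus\sigma^{-1}(S)$. We could therefore lower $p$ on $S$ and $v$ on $\sigma^{-1}(S)$ by a small constant, and obtain a smaller solution. This is impossible.

So there is a simple path $x_1,\dots,x_k$ with $p(x_k)=0$, where $x_{i+1}=\sigma(y_i)$ and $(x_i,y_i)$ is tight. Send $y^*$ to $x$ and $y_i$ to $x_i$ for $i<k$, and keep $\sigma$ elsewhere. This injection is tight, and the only point it frees is $x_k$. The last sentence of the lemma follows from Proposition \ref{prop:duality}.
\end{proof}

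By Section \ref{sec:free}, the three results of this section apply to the free problem as well.

\section{Absence of Unmatched Points}\label{sec:perfect}

Let $A\subset\cB$ be finite. In \eqref{eq:primal0}, each $y\in A$ only needs its $|A|$ nearest red points, because $c$ increases with distance. So there is an optimal injection $\sigma_A:A\to\cR$, and it is unique by Lemma \ref{lem:ties}. Consider the red points that are never used:
\[
Z:=\cR\setminus\bigcup_{A\subset\cB\text{ finite}}\sigma_A(A).
\]
This set is a factor. By comparison, it contains the unmatched red points of all minimal matchings at once.

\begin{prop}\label{prop:Z}
Almost surely, if a $\gamma$-minimal matching $M$ leaves $x_0\in\cR$ unmatched, then $x_0\in Z$.
\end{prop}

\begin{proof}
Every blue point $y$ is matched, since otherwise $F=\{x_0,y\}$ violates $(M)$. Let $\tau(y)$ be its partner. Fix a finite $A\subset\cB$, and put
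\[
G_0:=\tau(A),\qquad G:=\big(G_0\cup\sigma_A(A)\big)\setminus\{x_0\}.
\]
By $(M)$, the injection $\tau$ is optimal for $(G_0\cup\{x_0\},A)$. Let $(q,u)$ be a solution of that problem. By Proposition \ref{prop:duality}, $\tau$ is tight and $q(x_0)=0$. Hence $u\le c(x_0,\cdot)$, and $(q,u)$ restricts to a solution for $(G_0,A)$. Proposition \ref{prop:comp} and Corollary \ref{cor:mono} give
\[
v_{G,A}\le v_{G_0,A}\le u\le c(x_0,\cdot).
\]
Thus the least solution for $(G,A)$, extended by $p(x_0)=0$, is a solution for $(G\cup\{x_0\},A)$ whose injection omits $x_0$. That injection is optimal, and $G\cup\{x_0\}$ contains $\sigma_A(A)$. By uniqueness it equals $\sigma_A$. So $x_0\notin\sigma_A(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:1}]
By symmetry between the colors, it is enough to show that $Z$ is almost surely empty. Suppose instead that its intensity $\zeta$ is positive. By ergodicity, $Z$ is almost surely nonempty. Hence the intensity $\e(r)$ of the blue points with $\dist(y,Z)>r$ tends to $0$ as $r\to\infty$.

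For every finite $A$ and every $y\in A$ we have
\[
|\sigma_A(y)-y|\le\dist(y,Z),
\]
for otherwise $y$ could be served more cheaply by a point of $Z$. Take $A=\cB\cap Q_L$. If $y\in A$ is within distance $r$ of $Z$ and farther than $r$ from $\partial Q_L$, then $\sigma_A(y)\in(\cR\setminus Z)\cap Q_L$. Since $\sigma_A$ is injective, counting the points of $A$ and taking expectations gives
\[
L^d\le(1-\zeta)L^d+\e(r)L^d+2drL^{d-1}.
\]
Divide by $L^d$, and let $L\to\infty$ and then $r\to\infty$. We obtain $\zeta\le0$, a contradiction.
\end{proof}

\section{Barriers in the Plane}\label{sec:plane}

In this section $d=2$ and $\gamma=1$. We suppose that an invariant $1$-minimal matching $M$ exists. It is perfect by Theorem \ref{main:1}. Since $(\cR,\cB)$ is ergodic, almost every ergodic component of the law of $\omega:=(\cR,\cB,M)$ has the same Poisson marginal. We may therefore assume that $\omega$ is ergodic. Put
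\[
\xi:=\sum_{y\in\cB}\delta_y-\sum_{x\in\cR}\delta_x .
\]
Fix a smooth radial probability density $\eta$ supported in $D_1$, and let $\eta_r:=r^{-2}\eta(\cdot/r)$. The constants $C$ and $c_0$ below are positive and depend only on $\eta$.

The plan is as follows. We find a dual variable whose mean slope is strictly less than one. Two cones then let us flatten it on a large disc, which leaves room to insert a better test function.

\subsection{A stationary dual variable}

\begin{lemma}\label{lem:potential}
There is a $1$-Lipschitz function $u:\R^2\to\R$, measurable in $\omega$, whose gradient is stationary jointly with $\omega$, such that $u(0)=0$ and
\begin{equation}\label{eq:tight}
u(y)-u(x)=|x-y|\qquad\text{for all }(x,y)\in M.
\end{equation}
\end{lemma}

\begin{proof}
Let $K(\omega)$ be the set of $1$-Lipschitz functions satisfying \eqref{eq:tight}. It is convex and closed under locally uniform convergence.

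We first construct elements of $K(\omega)$ by the usual chain formula. Consider finite chains made of two kinds of steps. A step between any two points $z',z''$ has length $|z'-z''|$. A step from a blue point $y$ to its partner $x$ has length $-|x-y|$. A closed chain splits into closed chains that use each edge of $M$ at most once. By $(M)$ and the triangle inequality, each of these has nonnegative length.

Let $u_a(z)$ be the infimum of the lengths of chains from $a$ to $z$. Then $|u_a(z)|\le|z-a|$, the function $u_a$ is $1$-Lipschitz, and $u_a(x)\le u_a(y)-|x-y|$ for $(x,y)\in M$. So $u_a\in K(\omega)$. The construction is measurable, and it commutes with translations of $(a,z,\omega)$.

Now average, setting
\[
X_L:=L^{-2}\int_{Q_L}\nabla u_a\,da .
\]
The gradients of measurable selections of $K(\omega)$ form a bounded, convex, closed subset of $L^2(\PP\otimes e^{-|z|}dz)$. This subset contains every $X_L$. Hence a subsequence of $X_L$ converges weakly to $\nabla u$ for some selection $u$, which we normalize by $u(0)=0$. Translating $z$ and $\omega$ together by a vector $b$ changes $X_L$ by at most $C|b|/L$. So $\nabla u$ is stationary.
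\end{proof}

Suppose that $g$ has compact support and that $u+g$ is $1$-Lipschitz. By \eqref{eq:tight}, $g(y)-g(x)\le0$ on every edge. Since $M$ is perfect, summing over the edges gives
\begin{equation}\label{eq:max}
\int g\,d\xi\le0 .
\end{equation}

Let $m:=\E\nabla u$ and $w(z):=u(z)-m\cdot z$.

\begin{lemma}\label{lem:flat}
\begin{itemize}
\item[(a)] $\kappa:=1-|m|>0$.
\item[(b)] $\delta(r):=\big(\E|\nabla w*\eta_r(0)|^2\big)^{1/2}\to0$ as $r\to\infty$.
\item[(c)] $L^{-1}\sup_{D_{2L}}|w|\to0$ in probability as $L\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
If $|m|=1$, then $\nabla u=m$ almost everywhere, because $|\nabla u|\le1$. By \eqref{eq:tight}, every edge is then parallel to the fixed vector $m$. This has probability zero, so (a) holds.

By the mean ergodic theorem, $\int\chi(z)\nabla w(Lz)\,dz\to0$ in $L^2(\PP)$ for each $\chi\in C_c^\infty(\R^2)$. Taking $\chi=\eta$ gives (b). The functions $w(L\,\cdot)/L$ are $2$-Lipschitz and vanish at the origin, so the same convergence gives (c), by the Arzel\`a--Ascoli theorem.
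\end{proof}

\subsection{Estimates on the Poisson noise}

The next two lemmas do not involve the matching.

\begin{lemma}\label{lem:upper}
For $L\ge2$ there are random variables $N,H\ge0$, with $\E N^2\le CL^4$ and $\E H^2\le CL^2\log L$, such that
\[
\Big|\int f\,d\xi\Big|\le2r\Lip(f)\,N+H\,\|\nabla f*\eta_r\|_{L^2}
\]
for every $r\in[1,L/2]$ and every Lipschitz function $f$ supported in $D_{2L}$.
\end{lemma}

\begin{proof}
Let $\Lambda:=(-4L,4L)^2$, and let $N$ be the number of points in $\Lambda$. Let $H$ be the norm of $\xi*\eta$ in the dual of $H^1_0(\Lambda)$, the latter being normed by $\|\nabla\cdot\|_{L^2}$. The difference $f-f*\eta_r*\eta$ is supported in $\Lambda$ and bounded by $2r\Lip(f)$. Moreover
\[
\Big|\int f*\eta_r*\eta\,d\xi\Big|=\Big|\int(f*\eta_r)(\xi*\eta)\,dz\Big|\le H\,\|\nabla f*\eta_r\|_{L^2}.
\]
It remains to bound $H$. The Dirichlet Green function of $\Lambda$ satisfies
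\[
0\le\Gamma(z,z')\le\frac1{2\pi}\log\frac{12L}{|z-z'|}.
\]
The field $\xi*\eta$ has mean zero and covariance $2(\eta*\eta)(z-z')$. Therefore
\[
\E H^2=2\int_\Lambda\int_\Lambda\Gamma(z,z')\,(\eta*\eta)(z-z')\,dz\,dz'\le CL^2\log L.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:lower}
For large $L$ there is a random $1$-Lipschitz function $\varphi$, supported in $D_L$, with
\[
\E\int\varphi\,d\xi\ge c_0L^2\sqrt{\log L},\qquad \E\Big(\int\varphi\,d\xi\Big)^2\le CL^4\log L .
\]
\end{lemma}

\begin{proof}
Let $S:=[-L/4,L/4]^2\subset D_{L/2}$, and let $n$ be the smaller of $|\cR\cap S|$ and $|\cB\cap S|$. Using independent randomness, select $n$ red points $x_i$ and $n$ blue points $y_i$ uniformly among those in $S$. Given $n$, they are independent and uniform in $S$.

By Kantorovich duality there is a $1$-Lipschitz function $\psi$, depending measurably on the selected points, such that $\psi(0)=0$ and $\sum_i(\psi(y_i)-\psi(x_i))$ is the least length of a perfect matching of these points. Let $\varphi(z)$ be $\psi(z)$ truncated to the interval $[-(L-|z|)_+,(L-|z|)_+]$. Then $\varphi$ is $1$-Lipschitz, is supported in $D_L$, and equals $\psi$ on $S$.

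We split $\E\int\varphi\,d\xi$ into three parts. By Theorem \ref{thm:AKT} and scaling, the selected points contribute at least a constant times $L^2\sqrt{\log L}$. The other points of $S$ contribute at most $L\,\E|\xi(S)|\le CL^2$ in absolute value. The points outside $S$ are independent of $\varphi$, so they contribute zero. This proves the first bound. The second is Lemma \ref{lem:upper} with $r=1$.
\end{proof}

\subsection{Comparison with cones}

\begin{proof}[Proof of Theorem \ref{main:2}]
Fix $\e\in(0,1/2)$ and $r\ge1$, and take $L\ge r/\e$ large. Put $b(z):=\kappa(|z|-L)_+$. The two barriers $m\cdot z\pm b(z)$ are $1$-Lipschitz. Hence so is
\[
\tilde u(z):=\max\Big\{m\cdot z-b(z),\ \min\big\{u(z),\ m\cdot z+b(z)\big\}\Big\},
\]
and $\tilde u(z)=m\cdot z$ on $D_L$.

Let $\mathcal E_L$ be the event that $|w|\le\kappa\e L$ on the circle $\partial D_{(1+\e)L}$. By Lemma \ref{lem:flat}, $\PP(\mathcal E_L)\to1$. On $\mathcal E_L$ we have $\tilde u=u$ on that circle. So the function
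\[
f:=(u-\tilde u)\,\mathbf 1_{D_{(1+\e)L}}
\]
is $2$-Lipschitz, and it equals $w$ on $D_L$.

Let $\varphi$ be given by Lemma \ref{lem:lower}. On $\mathcal E_L$, the function $u-f+\kappa\varphi$ is continuous. It equals $m\cdot z+\kappa\varphi$ on $D_L$, it equals $\tilde u$ on $D_{(1+\e)L}\setminus D_L$, and it equals $u$ elsewhere. Since $|m|+\kappa=1$, it is $1$-Lipschitz. By \eqref{eq:max},
\begin{equation}\label{eq:key}
\kappa\int\varphi\,d\xi\le\int f\,d\xi\qquad\text{on }\mathcal E_L.
\end{equation}

We now take expectations on $\mathcal E_L$. Lemma \ref{lem:lower} and the Cauchy--Schwarz inequality give
\[
\E\Big[\mathbf 1_{\mathcal E_L}\int\varphi\,d\xi\Big]\ge\big(c_0-C\,\PP(\mathcal E_L^c)^{1/2}\big)L^2\sqrt{\log L}.
\]
For the right side of \eqref{eq:key}, note that $\nabla f*\eta_r$ equals $\nabla w*\eta_r$ on $D_{L-r}$. It vanishes outside $D_{(1+\e)L+r}$. It is bounded by $2$ on the annulus in between, whose area is at most $C\e L^2$. By stationarity,
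\[
\E\big[\mathbf 1_{\mathcal E_L}\|\nabla f*\eta_r\|_{L^2}^2\big]\le C\big(\delta(r)^2+\e\big)L^2 .
\]
Lemma \ref{lem:upper} and the Cauchy--Schwarz inequality then yield
\[
\E\Big[\mathbf 1_{\mathcal E_L}\int f\,d\xi\Big]\le CrL^2+C\big(\delta(r)+\sqrt\e\big)L^2\sqrt{\log L}.
\]
Insert both bounds in \eqref{eq:key}, divide by $L^2\sqrt{\log L}$, and let $L\to\infty$. We find
\[
\kappa c_0\le C\big(\delta(r)+\sqrt\e\big).
\]
The right side tends to zero as $r\to\infty$ and $\e\to0$. This contradicts $\kappa>0$.
\end{proof}

\section{Infinite-volume Limit}\label{sec:limit}

From now on $\gamma<0$, and $v_{G,A}$ refers to the least solution of the free problem. By Corollary \ref{cor:mono}, it decreases in $G$ and increases in $A$. For $y\in\cB$ define
\[
v^-_{\cR}(y):=\sup_{A\ni y}\,\inf_{G}\,v_{G,A}(y),\qquad v^+_{\cR}(y):=\inf_{G}\,\sup_{A\ni y}\,v_{G,A}(y),
\]
where $G\subset\cR$ and $A\subset\cB$ range over finite sets. These functions are measurable and commute with translations. By \eqref{eq:bounds} they take values in $(-\infty,0]$. We write $v^\pm_{\cR\setminus x}$ for the same functions after the red point $x$ is removed.

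An \emph{exhaustion} is a sequence of finite sets $G_n\uparrow\cR$ and $A_n\uparrow\cB$. By monotonicity, every exhaustion satisfies
\begin{equation}\label{eq:sandwich}
v^-_{\cR}\le\liminf_{n\to\infty}v_{G_n,A_n}\le\limsup_{n\to\infty}v_{G_n,A_n}\le v^+_{\cR}.
\end{equation}

For $v:\cB\to(-\infty,0]$ and $z\notin\cB$, put
\[
\Phi_v(z):=\max\Big\{0,\ \sup_{y\in\cB}\big(v(y)+|z-y|^\gamma\big)\Big\}.
\]
Call $y$ a \emph{buyer} of $z$ for $v$ if $v(y)+|z-y|^\gamma=\Phi_v(z)$. Since $|z-y|^\gamma\to0$ as $y\to\infty$, a buyer exists whenever $\Phi_v(z)>0$. By Lemma \ref{lem:ties}, almost every $z$ has at most one buyer, and has none if $\Phi_v(z)=0$. Lemma \ref{lem:poisson}(a) now shows that, almost surely, for both signs,
\begin{equation}\label{eq:regular}
\begin{array}{c}
\text{each }x\in\cR\text{ has at most one buyer for }v=v^\pm_{\cR\setminus x},\\
\text{and it has one exactly when }\Phi_v(x)>0.
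\end{array}
\end{equation}
We define two factors by
\[
M^\pm:=\big\{(x,y)\in\cR\times\cB:\ y\text{ is the buyer of }x\text{ for }v^\pm_{\cR\setminus x}\big\}.
\]

\begin{lemma}\label{lem:conv}
Fix a sign, a point $x\in\cR$, and an exhaustion along which $v_{G_n\setminus\{x\},A_n}\to v^\pm_{\cR\setminus x}$ pointwise. Let $M_n$ be the optimal matching for the free problem $(G_n,A_n)$. Then, for each $y\in\cB$ and all large $n$, we have $(x,y)\in M_n$ if and only if $(x,y)\in M^\pm$.
\end{lemma}

\begin{proof}
Write $v_n:=v_{G_n\setminus\{x\},A_n}$ and $v:=v^\pm_{\cR\setminus x}$, and let
\[
a_n:=\max\Big\{0,\ \max_{y\in A_n}\big(v_n(y)+|x-y|^\gamma\big)\Big\}.
\]
Since $v_n\le0$ and $|x-y|^\gamma\to0$ as $y\to\infty$, we have $a_n\to\Phi_v(x)$. By Lemma \ref{lem:insert}, if $(x,y)\in M_n$ then $v_n(y)+|x-y|^\gamma=a_n$. If this happens for infinitely many $n$, then $y$ is the buyer of $x$.

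Conversely, suppose that $x$ has a buyer. Then $\Phi_v(x)>0$ by \eqref{eq:regular}. For large $n$, Lemma \ref{lem:insert} shows that $M_n$ matches $x$ to some $y_n$ with $|x-y_n|^\gamma\ge a_n\ge\Phi_v(x)/2$. So the $y_n$ lie in a finite set. By the first part, they are eventually equal to the buyer.
\end{proof}

\begin{prop}\label{prop:limit}
Write $v^\pm:=v^\pm_{\cR}$, and let $p^\pm(x):=\Phi_{v^\pm}(x)$ for $x\in\cR$. Almost surely, $M^\pm$ is a perfect $\gamma$-minimal matching, and
\begin{equation}\label{eq:limitdual}
v^\pm(y)\le c(x,y)+p^\pm(x)\quad\text{on }\cR\times\cB,\qquad\text{with equality on }M^\pm .
\end{equation}
\end{prop}

\begin{proof}
For each sign there is an exhaustion along which $v_{G_n,A_n}\to v^\pm$, and also $v_{G_n\setminus\{x\},A_n}\to v^\pm_{\cR\setminus x}$ for every $x\in\cR$. Indeed, for the minus sign take $A_n:=\cB\cap D_n$. Then take $G_n$ so large that the inner infima in the definition are attained within $1/n$, for all $y\in A_n$, both for $\cR$ and for each $\cR\setminus\{x\}$ with $x\in D_n$. For the plus sign take $G_n:=\cR\cap D_n$ first, and then choose $A_n$ in the same way.

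By Lemma \ref{lem:conv}, the optimal matchings $M_n$ converge edge by edge to $M^\pm$, which is therefore a matching. By \eqref{eq:bounds}, $p_{G_n,A_n}\to p^\pm$ pointwise. Passing to the limit in Proposition \ref{prop:duality} gives \eqref{eq:limitdual}.

Suppose that $M^\pm$ leaves $x\in\cR$ unmatched. Then in $M_n$ the point $x$ is either unmatched, or matched to some $y_n$, and these $y_n$ tend to infinity. In the first case $p_{G_n,A_n}(x)=0$, by \eqref{eq:free}. In the second case $p_{G_n,A_n}(x)\le|x-y_n|^\gamma$. So $p^\pm(x)=0$. In the same way, $v^\pm(y)=0$ at each unmatched blue point $y$. Since $c<0$, it follows from \eqref{eq:limitdual} that unmatched points of both colors cannot coexist.

On the other hand, the unmatched points of the two colors have the same intensity, by Lemma \ref{lem:poisson}(b). If it were positive, both kinds would exist almost surely, by ergodicity. So $M^\pm$ is perfect. Summing \eqref{eq:limitdual} over a finite $M^\pm$-closed set gives $(M)$.
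\end{proof}

\section{Coincidence of Matchings}\label{sec:coincide}

\subsection{The two extreme states}

If $M^+$ and $M^-$ differ, they do so along infinite alternating paths. Shifting the matching along half of such a path frees a red point without changing the dual variables. The comparison principle turns this into a tie, and ties have probability zero.

\begin{prop}\label{prop:same}
Almost surely, $M^+=M^-$.
\end{prop}

\begin{proof}
We first show that $M^+$ is tight for $(p^-,v^-)$. Put $g:=p^+-p^-$ on $\cR$ and $h:=v^+-v^-$ on $\cB$. Both are nonnegative. By \eqref{eq:limitdual},
\[
h(y)\le g(x)\quad\text{for }(x,y)\in M^-,\qquad h(y)\ge g(x)\quad\text{for }(x,y)\in M^+ .
\]
Both matchings are perfect factors. Applying Lemma \ref{lem:poisson}(b) along $M^-$ and then along $M^+$, we obtain
\[
\E\sum_{y\in\cB\cap Q_1}\arctan h(y)\le\E\sum_{x\in\cR\cap Q_1}\arctan g(x)\le\E\sum_{y\in\cB\cap Q_1}\arctan h(y).
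\]
These expectations are finite, so equality holds. Hence, almost surely, $h(y)=g(x)$ on every edge of $M^+$. Since $M^+$ is tight for $(p^+,v^+)$, it is tight for $(p^-,v^-)$ too.

Now suppose that $M^-(x)\ne M^+(x)$ for some $x\in\cR$. Define
\[
x_0:=x,\qquad y_k:=M^-(x_k),\qquad x_{k+1}:=M^+(y_k).
\]
The map $x_k\mapsto x_{k+1}$ is a bijection of $\cR$. So either the sequence returns to $x_0$, or its terms are all distinct. A return would give two distinct tight matchings of the same finite set. They would have equal costs, contrary to Lemma \ref{lem:ties}. So the $x_k$ are distinct.

Let $\tau(y_k):=x_{k+1}$ for $k\ge0$, and let $\tau(y):=M^-(y)$ for all other blue points. Then $\tau:\cB\to\cR\setminus\{x\}$ is injective, and it is tight for $(p^-,v^-)$. For each finite $A$, the pair $(p^-,v^-)$ thus restricts to a solution of the free problem $(\tau(A),A)$. By Proposition \ref{prop:comp}, $v_{\tau(A),A}\le v^-$ on $A$. Since $x\notin\tau(A)$, we conclude that $v^-_{\cR\setminus x}\le v^-$. The reverse inequality is immediate from the definition. So
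\[
v^-_{\cR\setminus x}=v^- .
\]
But the two edges joining $x$ to $M^-(x)$ and to $M^+(x)$ are both tight for $(p^-,v^-)$. Thus $x$ has two buyers for $v^-_{\cR\setminus x}$, which contradicts \eqref{eq:regular}.
\end{proof}

\begin{corollary}\label{cor:same}
Almost surely, $v^+_{\cR}=v^-_{\cR}$, and $v^+_{\cR\setminus x}=v^-_{\cR\setminus x}$ for all $x\in\cR$.
\end{corollary}

\begin{proof}
By Propositions \ref{prop:limit} and \ref{prop:same} and Lemma \ref{lem:poisson}(a), almost surely almost every $z$ has a common buyer $y(z)$ for $v^+$ and $v^-$. The functions $\Phi_{v^\pm}$ are locally Lipschitz on the connected set $\R^d\setminus\cB$. At such a point $z$, each of them is touched from below by $v^\pm(y(z))+|\cdot-y(z)|^\gamma$. Their gradients therefore agree almost everywhere, and $\Phi_{v^+}-\Phi_{v^-}$ is constant.

We have $0\le\Phi_{v^\pm}(z)\le\dist(z,\cB)^\gamma$, and $\cB$ has arbitrarily large holes. So the constant is zero. For $z$ close enough to a given $y\in\cB$, we have $\Phi_{v^\pm}(z)=v^\pm(y)+|z-y|^\gamma$. Hence $v^+(y)=v^-(y)$. The second claim follows from the first by Lemma \ref{lem:poisson}(a).
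\end{proof}

\subsection{Arbitrary minimal matchings}

\begin{proof}[Proof of Theorem \ref{main:3}]
(a) By Proposition \ref{prop:limit}, the factor $M^*:=M^-$ is $\gamma$-minimal. Let $M$ be any $\gamma$-minimal matching. Choose an exhaustion for which each $G_n\cup A_n$ is $M$-closed. By Section \ref{sec:free}, the restriction of $M$ to $G_n\cup A_n$ is the optimal matching for the free problem.

Fix $x\in\cR$. By \eqref{eq:sandwich}, applied to $\cR\setminus\{x\}$, and by Corollary \ref{cor:same}, we have $v_{G_n\setminus\{x\},A_n}\to v^-_{\cR\setminus x}$. Lemma \ref{lem:conv} shows that $(x,y)\in M$ if and only if $(x,y)\in M^*$. So $M=M^*$.

(b) Suppose that the claim fails for some $x\in\cR$. Then there are configurations that agree with $(\cR,\cB)$ on $D_n$, and $\gamma$-minimal matchings $M_n$ of them, none of which contains the edge $(x,M^*(x))$. Along a subsequence, $M_n$ converges edge by edge to a matching $M\ne M^*$ of $(\cR,\cB)$. We show that $M$ is $\gamma$-minimal, which contradicts (a).

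Let $F$ be a finite $M$-closed set, and let $M'$ be any matching of $F$. For large $n$, the matchings $M_n$ and $M$ have the same edges inside $F$. Every other edge of $M_n$ that meets $F$ has its second endpoint far away, so the total cost of these edges tends to zero. Let $F_n$ consist of $F$ and the $M_n$-partners of its points. This set is $M_n$-closed, and $M'$ is a competitor in the free problem on $F_n$. So the cost of $M_n|_{F_n}$ is at most that of $M'$. In the limit, the cost of $M|_F$ is at most that of $M'$. By Section \ref{sec:free}, this is $(M)$.
\end{proof}

\end{document}
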